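# Automorphisms of semitoric systems in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $M$ be a semitoric integrable system with any number of degrees of freedom and let $B$ be its momentum image. We compute the sheaf of automorphisms of $M$ over $B$. Its higher cohomology is that of the set of focus-focus values, and it vanishes once an infinite cyclic cover is added to the structure. From this we derive the classification of semitoric systems in every dimension, with no simplicity assumption. Besides a polytope and Taylor series, the answer involves winding numbers. From dimension six on, these distinguish infinitely many systems which are locally isomorphic over $B$.

## 1. Introduction

An integrable system on a $2n$-dimensional symplectic manifold is toric if all $n$ flows are periodic, and then Delzant's theorem [Del] reduces it to a polytope. The next case is that of *semitoric* systems, where $n-1$ flows are periodic and all singularities are non-degenerate without hyperbolic blocks. Focus-focus singularities now occur, and they bring monodromy and moduli with them. Pelayo and Vũ Ngọc [PV1], [PV2] classified the simple semitoric systems in dimension four, and Palmer, Pelayo and Tang [PPT] treated the non-simple ones. Extending this to higher dimensions has been an open problem (see [PV3], [Wa]). We solve it here.

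There are two invariants, both defined in section 4. The first is the *base*: the momentum image $B$, its action functions, and a formal coordinate along each component $B_j$ of the focus-focus locus. The second is the *winding class*, a system of locally constant integer functions on the intersections $B_j\cap B_k$. Both are described by axioms which do not mention a manifold.

**1.1. Theorem.** *In every dimension, taking the base and the winding class induces a bijection from isomorphism classes of semitoric systems onto isomorphism classes of pairs consisting of a semitoric base and a winding class on it.*

In section 7 we show that a compact base is determined by a polytope and by jets along $B_f:=\bigcup B_j$. If the $B_j$ are disjoint there is no winding class, and we get a list of invariants in the style of [PV1] (Theorem 7.2).

The method is the one by which Knop [Kn] proved Delzant's conjecture on multiplicity free manifolds. He writes the sheaf of automorphisms over the momentum polytope as a quotient of the sheaf of smooth functions by a sheaf of integral affine functions, and shows that it is acyclic. Then $H^1=0$ turns local isomorphisms into global ones, and $H^2=0$ lets local models be glued. In our setting the focus-focus locus plays the role of the walls of the Weyl chamber, and the computation gives:

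**1.2. Theorem.** *The sheaf $\mathcal A$ on $B$ of automorphisms which fix all focus-focus orbits is abelian, and $H^p(B,\mathcal A)\cong H^p(B_f,\mathbb Z)$ for $p\ge1$.*

In dimension four $B_f$ is discrete and these groups vanish. In higher dimensions they need not, and local data really fail to determine the system (Corollary 7.3). We restore the vanishing by unrolling the non-periodic flow. The winding class records what this cover adds.

We end with some remarks on earlier work. The sheaf approach to Lagrangian fibrations goes back to Duistermaat [Du], and Zung [Zu] developed general characteristic classes for singular ones. For semitoric systems in higher dimensions, Wacheux [Wa] studied local models, action asymptotics and convexity; see also [RWZ], and [ST] for connectedness of fibers. The construction in section 3 is a version with parameters of those of Vũ Ngọc [VN1] and Pelayo–Tang [PT]. For once-pinched fibers in dimension six compare Castaño-Bernard [CB]. The cuts in section 7 come from [VN2]. The winding class is modeled on the paintings of Karshon and Tolman [KT], who classify tall complexity one torus actions without a further integral. To our knowledge, no classification of semitoric systems was available for any $n\ge3$.

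**Notation:** $T$ is a torus of dimension $n-1$ with Lie algebra $\mathfrak t$ and lattice $\Lambda=\ker\exp$. We fix a total order on the group $\Lambda$. Points of $\mathfrak t^*\times\mathbb R$ are written $(\alpha,c)$, and $\mathrm{Aff}$ is the group of functions $\langle\alpha,\lambda\rangle+\mathrm{const}$ with $\lambda\in\Lambda$. A function on a subset is *smooth* if it extends smoothly near every point. It is *flat* along a closed set if it vanishes there with all derivatives. A *Delzant cone* is defined by affine inequalities whose linear parts extend to a basis of the lattice.

Hamiltonian vector fields are given by $\iota(X_f)\omega=-df$. For a map $F:M\to\mathfrak t^*\times\mathbb R$ we put $M_U=F^{-1}(U)$, and $\varphi_f$ is the time one flow of $f\circ F$. We use three standard facts.

(T1) A proper moment map of a torus action on a connected manifold has connected fibers and is open onto its image, which is convex and locally polyhedral ([LMTW], [Sj]).

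(T2) Over a small neighborhood of a point of a Delzant cone there is a toric manifold whose moment map is proper with connected fibers, and it is unique. Its automorphisms are locally time one flows of smooth functions of the moment map ([Del], [LT], or the abelian case of [Kn]).

(T3) An equivariant diffeomorphism of a $T$-manifold which preserves every orbit has the form $x\mapsto\tau(x)x$, with $\tau$ smooth, invariant and $T$-valued [HS]. Invariant smooth functions on a toric manifold, possibly with parameters, are smooth functions of the moment map and the parameters [Sch].

## 2. Normal forms and fibers

**2.1. Definition.** A *semitoric system* is a connected symplectic $2n$-manifold $M$ with an effective $T$-action, a proper moment map $\Phi$ and an invariant smooth function $H$, such that all critical points of $F=(\Phi,H)$ are non-degenerate and have no hyperbolic block. An *isomorphism* is an equivariant symplectomorphism which pulls $(\Phi',H')$ back to $(\Phi,g(\Phi,H))$, with $g$ smooth and $\partial g/\partial c>0$.

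Put $\Delta=\Phi(M)$ and $B=F(M)$. We need two models. Let $b=(\alpha_0,c_0)$, assume that $\Delta$ is a Delzant cone near $\alpha_0$, and let $X$ be the corresponding toric $T$-manifold. For a small convex neighborhood $U$ of $b$ in $\Delta\times\mathbb R$ put
$$N=\{(x,c)\in X\times\mathbb R\mid(\Phi(x),c)\in U\},\qquad F(x,c)=(\Phi(x),c).$$
The *flow box* is $Y=N\times\mathbb R$ with the form $\omega_X+dc\wedge dt$. Here $X_H=\partial_t$.

Call $\ell\in\mathrm{Aff}$ *transversal* if $d\ell>0$ in $\Lambda$, the *wall* $W=\Delta\cap\{\ell=0\}$ is not empty, and at each point of $W$ the primitive facet normals of $\Delta$ together with $d\ell$ extend to a basis of $\Lambda$. Let $\ell$ be transversal with $\ell(\alpha_0)=0$. Then the circle generated by $\ell$ acts freely on $X$. Let $q$ be smooth on $U$ with $q(b)=0$ and $\partial q/\partial c>0$, and put $w=\ell+iq$.

Give $\mathbb C^2$ the form $-\frac1{2\pi}\mathrm{Im}(dz_1\wedge dz_2)$. The flows of $\mathrm{Re}(z_1z_2)$ and $\mathrm{Im}(z_1z_2)$ are $(e^{2\pi it}z_1,e^{-2\pi it}z_2)$ and $(e^{2\pi t}z_1,e^{-2\pi t}z_2)$. The *focus model* is
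$$Z(w)=\{(z,y)\in\mathbb C^2\times N\mid z_1z_2=w(F(y))\}/S^1,$$
where $S^1$ acts by the flow of $\mathrm{Re}(z_1z_2)-\ell$. It is open in a symplectic reduction of $\mathbb C^2\times X$, and it inherits $F$ and the $T$-action from $N$. A splitting $X=T^*S^1\times X'$ identifies it with an open subset of $\mathbb C^2\times X'$.

Call a $T$-orbit *stationary* if $X_H$ is tangent to it.

**2.2. Lemma.** *Every $T$-orbit $O$ has an invariant neighborhood of one of the following kinds.*

*(R) $O$ is not stationary, and the neighborhood is open in a flow box.*

*(E) $O$ is stationary, and there is a function $A(\alpha,c)$ with $\partial A/\partial c>0$ such that $(\Phi,A\circ F)$ is the moment map of a toric action of $T\times S^1$.*

*(F) $O$ is stationary, the neighborhood is open in some $Z(w)$, and $z=0$ on $O$.*

*Proof:* If $O$ is not stationary, choose an invariant hypersurface through $O$ transverse to $X_H$. Its characteristic line field is tangent to the fibers of $\Phi$ and transverse to those of $H$. Hence its intersection with $\{H=c_0\}$ is a toric $T$-manifold $X$, and the hypersurface is isomorphic to $N$. The flow of $H$ gives (R).

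A stationary $O$ is a compact orbit of the $\mathbb R^n$-action generated by $F$. We apply the normal form theorem of Eliasson and Miranda–Zung ([El], [MZ], see also [VW]). In the absence of hyperbolic blocks it identifies a neighborhood of $O$ with a neighborhood of $(S^1)^r\times\{0\}$ in $T^*(S^1)^r\times\mathbb C^e\times(\mathbb C^2)^m$. Moreover, $F$ differs from the standard map by a local diffeomorphism of $\mathbb R^n$. The components of the standard map are the $r$ momenta, the functions $\pi|u_k|^2$ on $\mathbb C^e$, and the real and imaginary parts of the $m$ products $z_1z_2$.

In this model, the only functions of the standard map with $1$-periodic flow are, up to constants, the integral combinations of the momenta, the $\pi|u_k|^2$ and the real parts. So $T$ is a subtorus of the standard torus, which has dimension $n-m$. If $m=0$ we get (E). Otherwise $m=1$, the tori coincide, and we get (F). The signs of $\ell$ and $q$ are adjusted by the symplectic maps $(z_2,-z_1)$ and $(\bar z_2,\bar z_1)$. ∎

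Orbits of kind (F) are called *focus orbits*. Let $h_-(\alpha)$ and $h_+(\alpha)$ be the minimum and the maximum of $H$ on $\Phi^{-1}(\alpha)$. These functions are continuous because $\Phi$ is proper and open onto $\Delta$. Put
$$B^{\rm mid}=\{(\alpha,c)\mid\alpha\in\Delta,\ h_-(\alpha)<c<h_+(\alpha)\}.$$

**2.3. Proposition.** *i) $B=\{(\alpha,c)\mid\alpha\in\Delta,\ h_-(\alpha)\le c\le h_+(\alpha)\}$, and $h_-<h_+$ in the interior of $\Delta$.*

*ii) Over $B\setminus B^{\rm mid}$ each fiber of $F$ is one orbit of kind (E). The map $M_{B^{\rm mid}}/T\to B^{\rm mid}$ is a topological circle bundle, oriented by $X_H$.*

*iii) The set of focus orbits in $M/T$ has a locally finite family of components, indexed by $j\in J$. The $j$-th one is mapped homeomorphically onto a set $B_j\subset B^{\rm mid}$, which is a graph over the whole wall $W_j$ of a transversal $\ell_j$.*

*Proof:* Near an orbit of kind (R), the space $M/T$ has coordinates $(\alpha,c,t)$. Near a focus orbit it has the topological coordinates $(\alpha,c,|z_1|^2-|z_2|^2)$. In both cases the last coordinate increases along $X_H$.

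In case (E), the reduced space $\Phi^{-1}(\alpha)/T$ lies locally over a vertical segment of a Delzant cone, and $O$ lies over an end point. If the segment is a point, then $\alpha\in\partial\Delta$ and $O$ is isolated in the reduced space. Otherwise $O$ is the center of a disc on which $H$ has a strict extremum, with circles as level sets.

By (T1), each reduced space is therefore a point or a closed connected surface. In the second case, the components of the level sets of $H$ form a compact connected $1$-manifold with boundary on which $H$ is locally injective. This is an interval, and $H$ is injective on it. So i) and ii) follow.

The set of focus orbits is closed, and $\ell$ is locally constant on it. By the model and (T1), a component maps to its wall by a proper local homeomorphism. The wall is convex, so this map is a homeomorphism. ∎

The coordinate $q$ is not unique, but its Taylor series is.

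**2.4. Lemma.** *Let $Z(\ell+iq)$ be a normal form at a focus orbit $O$. Then $Z(\ell+iq')$ is a normal form at $O$ if and only if $r=q'-q$ is flat along $\{\ell=q=0\}$ near $F(O)$.*

*Proof:* Suppose that both are normal forms. Reduce by a subtorus complementary to the circle of $\ell$, at a point of the wall which lies in the interior of $\Delta$. We obtain two normal forms of one focus-focus point in dimension four. By [VN1], Lemma 4.1, two such normal forms have the same hyperbolic component up to a sign and a flat function. The sign is fixed by $\partial q/\partial c>0$. Such points are dense in the wall, so $r$ is flat.

Conversely let $r$ be flat. Use $(\alpha,q)$ as coordinates and put $q_t=q+tr$. On $Z(\ell+iq)$ the function $r$ vanishes to infinite order along $\{z_1=0\}$. Hence
$$G_t=\frac{r\,\log|z_1|}{2\pi\,\partial q_t/\partial q}$$
is smooth and invariant near $O$, and flat along $O$. We have $X_{q_t}G_t=r$, so $X_{G_t}q_t=-r$. Thus the flow $\chi_t$ of $G_t$ preserves $\Phi$ and satisfies $q_t\circ\chi_t=q$. Compose the given normal form with $\chi_1$. ∎

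By a partition of unity we obtain a function $q_j$ near all of $B_j$, unique up to functions flat along $B_j$. Put $w_j=\ell_j+iq_j$, $B_f=\bigcup B_j$ and $J_b=\{j\mid b\in B_j\}$.

## 3. The local model

The results of this section are local. They hold for every *piece*, by which we mean a Hamiltonian $T$-manifold with a map $F=(\Phi,H)$ that is proper onto its image, has connected fibers, and has the normal forms of Lemma 2.2.

A *section* over $U$ is an equivariant smooth map $s:N\to M$ with $F\circ s=F$ and $s^*\omega=\omega_X$. Then
$$E_s:Y\to M,\qquad(y,t)\mapsto\varphi_{tc}(s(y))$$
pulls $\omega$ back to $\omega_X+dc\wedge dt$, so it is a local symplectomorphism. By (R), a section passes through every non-stationary orbit.

**3.1. Lemma.** *Let $s,s'$ be sections. Assume that the flow of $H$ takes the orbit $s(N_b)$ to $s'(N_b)$ in time $t_0$. Then near $b$ we have $s'=\varphi_f\circ s$, with $f$ smooth and $\frac{\partial f}{\partial c}(b)=t_0$.*

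*Proof:* Non-stationary orbits have connected stabilizers by (R). So $E_s$ is injective on $N_b\times\{t_0\}$, and hence near it. We may therefore regard $s'$ as a section of $Y$. By (T3) it has the form $y\mapsto(\exp(\xi)y,t)$, where $\xi:U\to\mathfrak t$ and $t:U\to\mathbb R$ are smooth. Put $\beta=\langle d\alpha,\xi\rangle+t\,dc$. Then $s'^*\omega=\omega_X-F^*d\beta$. Hence $\beta$ is closed, and we take $f$ with $df=\beta$. ∎

The focus model has the two sections
$$s^-(y)=[(w,1),y],\qquad s^+(y)=[(1,w),y].$$
Over $b$, the first lies on the flow line which enters the focus orbit and the second on the one which leaves it. Consider the multivalued function
$$a(w)=-\tfrac1{2\pi}\,\mathrm{Im}(w\log w-w).$$
Its branches differ by integral multiples of $\ell$. Its derivatives are $a_q=-\frac1{2\pi}\log|w|$ and $a_\ell=-\frac1{2\pi}\arg w$. Hence $\varphi_{a(w)}$ is well defined where $w\ne0$, and it sends $[(z_1,z_2),y]$ to $[(z_1/w,z_2w),y]$. In particular
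$$\varphi_{a(w)}\circ s^-=s^+.\tag{3.1}$$
If $r$ is flat along $\{w=0\}$, then
$$a(w+ir)-a(w)=-\frac r{2\pi}\int_0^1\log|w+itr|\,dt\tag{3.2}$$
is smooth and flat along $\{w=0\}$.

Now let $w_1,\dots,w_k$, $k\ge1$, be coordinates as above which vanish at $b$, and let $S$ be smooth on $U$. Define blocks
$$D_j=\{|z_1|\le1,\ |z_2|\le1\}\subset Z(w_j)\quad(j<k),$$
$$D_k=\{|z_1|\le e^{2\pi\,\partial S/\partial q_k},\ |z_2|\le1\}\subset Z(w_k).$$
For $U$ small, each block is proper over $U$ and has two disjoint boundary components. The incoming one is the image of $s^-$. The outgoing one is the image of $s^+$, or of $\varphi_S\circ s^+$ if $j=k$.

Glue the blocks cyclically, identifying each outgoing boundary with the next incoming one through $N$. The maps $E_s$ provide collars on which all the structure matches. The result is a piece
$$M(w_1,\dots,w_k;S),$$
which depends on $S$ only modulo $\mathrm{Aff}$. By (3.1), where no $w_j$ vanishes, the flow of
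$$A=a(w_1)+\dots+a(w_k)+S\tag{3.3}$$
carries the first incoming section once around and back to itself in time one.

An *action* is a local function $A$ with $\partial A/\partial c>0$ such that $(\Phi,A\circ F)$ is the moment map of a toric action of $T\times S^1$. Two actions differ locally by an element of $\mathrm{Aff}$. The branches of (3.3) are actions.

**3.2. Theorem.** *Let $M$ be a piece and $b\in F(M)$.*

*i) If there is no focus orbit over $b$, then there is an action near $b$.*

*ii) Let $O_1,\dots,O_k$ be the focus orbits over $b$ in cyclic order, and let $Z(w_j)$ be any normal form at $O_j$. Then near $b$ we have $M\cong M(w_1,\dots,w_k;S)$ for some smooth $S$.*

*Proof:* i) If the fiber contains an orbit of kind (E), it equals that orbit and there is nothing to prove. Otherwise the fiber modulo $T$ is a closed flow line, with minimal period $t_0$. Apply Lemma 3.1 with $s'=s$. We get $A$ with $\varphi_A\circ s=s$ and $\frac{\partial A}{\partial c}(b)=t_0$. The flow of $A$ is then periodic near the fiber and turns each circle once. So $A$ is an action.

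ii) Let $\psi_j$ be the normal form at $O_j$, defined on $\{|z_1|,|z_2|<\varepsilon\}$. Shrink $U$ so that $|w_j|<\varepsilon^2$. Every flow line of $q_j$ in $Z(w_j)$ meets this set in a non-empty connected subset. So $\psi_j$ extends to a local symplectomorphism $Z(w_j)\to M_U$ which preserves $F$ and commutes with all flows.

The circle over $b$ consists of the points $O_j$ and $k$ arcs, each of which is a flow line. The sections $\psi_j\circ s^+$ and $\psi_{j+1}\circ s^-$ meet the same arc. By Lemma 3.1,
$$\psi_{j+1}\circ s^-=\varphi_{f_j}\circ\psi_j\circ s^+\qquad(j\in\mathbb Z/k).$$
Replacing $\psi_2,\dots,\psi_k$ in turn by their composites with suitable flows, we achieve $f_1=\dots=f_{k-1}=0$. Put $S=f_k$.

The $\psi_j$ now define a local symplectomorphism $M(w_1,\dots,w_k;S)\to M_U$. It is bijective on the focus orbits and on the arcs over $b$, and it preserves stabilizers. So it is bijective on the fiber over $b$. By properness it is an isomorphism after shrinking $U$. ∎

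## 4. The invariants

**4.1. Definition.** A *semitoric base* $\mathfrak B$ consists of the following data.

i) A closed, convex, locally polyhedral set $\Delta\subset\mathfrak t^*$ with non-empty interior, and a set $B=\{\alpha\in\Delta,\ h_-(\alpha)\le c\le h_+(\alpha)\}$. Here $h_\pm$ are continuous, and $h_-<h_+$ in the interior of $\Delta$.

ii) A locally finite family of closed sets $B_j\subset B^{\rm mid}$, $j\in J$, each a graph over the wall of a transversal $\ell_j\in\mathrm{Aff}$. Near $B_j$ there is given a smooth function $q_j$ with $q_j|_{B_j}=0$ and $\partial q_j/\partial c>0$, up to functions flat along $B_j$.

iii) A sheaf of smooth functions on $B\setminus B_f$, called actions, which is a torsor under $\mathrm{Aff}$. Every action has $\partial A/\partial c>0$, and $(\alpha,A)$ is locally a diffeomorphism from $B$ onto an open subset of a Delzant cone. Near $b\in B_f$ the actions are, modulo $\mathrm{Aff}$, the branches of $\sum_{j\in J_b}a(w_j)+S$ for some smooth $S$.

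An *isomorphism* of bases is a diffeomorphism $(\alpha,c)\mapsto(\alpha,g(\alpha,c))$ with $\partial g/\partial c>0$, together with a bijection of the index sets, which preserves all these data.

By (3.2), the last condition in iii) does not depend on the representatives $q_j$. By Proposition 2.3, Lemma 2.4 and Theorem 3.2, every semitoric system has a base. Note that $B$ is a contractible manifold with corners. The set $B^{\rm mid}$ is contractible as well, since it is an interval bundle over a star-shaped set.

**4.2. Definition.** A *winding datum* on $\mathfrak B$ is a family of locally constant functions $\nu_{jk}:B_j\cap B_k\to\mathbb Z$, $j\ne k$, such that for each $b$ there are real numbers $\theta_j$, $j\in J_b$, with
$$\nu_{jk}(b)<\theta_j-\theta_k<\nu_{jk}(b)+1.$$
A *winding class* is a winding datum modulo the changes $\nu_{jk}\mapsto\nu_{jk}+m_j-m_k$, where $m\in\mathbb Z^J$.

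The numbers $\nu_{jk}(b)$ record the order of the points $\theta_j+\mathbb Z$ on the real line. In particular they give a cyclic order on $J_b$.

An *unrolling* of a piece over $U\subset B$ consists of two things:

- a $\mathbb Z$-covering of $M_{U\cap B^{\rm mid}}/T$ which restricts to the universal covering of each circle, with $1\in\mathbb Z$ acting in the positive direction;
- for each $j$, a continuous lift $o_j$ over $B_j\cap U$ of the $j$-th family of focus orbits.

Given an unrolling, define $\nu_{jk}(b)$ by
$$o_k(b)+\nu_{jk}(b)<o_j(b)<o_k(b)+\nu_{jk}(b)+1.$$
Distinct focus orbits never meet, so this is locally constant and is a winding datum.

Since $B^{\rm mid}$ and the $B_j$ are contractible, every semitoric system has an unrolling. The covering is unique up to isomorphism, and each $o_j$ is unique up to an integer $m_j$. So the system has a well defined winding class.

Fix $\mathfrak B$ and $\nu$. A *realization* over an open set $U\subset B$ is an unrolled piece with image $U$ whose focus loci, classes $q_j$, actions and numbers $\nu_{jk}$ are the given ones. Isomorphisms of realizations are required to preserve $F$, and they include an isomorphism of the coverings which respects the $o_j$.

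**4.3. Proposition.** *Every $b\in B$ has a neighborhood over which a realization exists. Any two realizations are isomorphic near $b$.*

*Proof:* Let $b\notin B_f$. Choose $U$ convex in the coordinates $(\alpha,A)$. By (T2) and Theorem 3.2 i), the piece exists and is unique. The same holds for the covering, since $U\cap B^{\rm mid}$ is contractible.

Let $b\in B_f$. Number $J_b$ in the cyclic order given by $\nu$, and take $M(w_1,\dots,w_k;S)$ with $S$ from 4.1 iii). Choose lifts $o_j$ which give the numbers $\nu_{jk}(b)$. By local constancy they give $\nu$ near $b$. This is a realization.

By Lemma 2.4 and Theorem 3.2 ii), any other realization is isomorphic near $b$ to some $M(w_1,\dots,w_k;S')$. The actions agree, and the complement of $B_f$ is locally connected near $b$, so $S'-S\in\mathrm{Aff}$. Hence the two pieces are isomorphic. Lift the isomorphism to the coverings so that it respects $o_1(b)$. As the $\nu_{j1}(b)$ agree, it respects every $o_j(b)$. By continuity it respects the $o_j$ near $b$. ∎

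## 5. Automorphisms and their cohomology

Let $\widetilde{\mathcal A}$ be the sheaf of automorphisms of a realization. Let $\mathcal A$ be the sheaf of those equivariant symplectomorphisms of the underlying piece which preserve $F$ and each focus orbit.

For smooth $f$, the flow of $f\circ F$ preserves each focus orbit. Its lift to the covering therefore fixes the $o_j$. Denote the lifted time one map by $\tilde\varphi_f$.

**5.1. Theorem.** *The map $f\mapsto\tilde\varphi_f$ induces an isomorphism $\mathcal C^\infty_B/\mathrm{Aff}\cong\widetilde{\mathcal A}$. Moreover, there is an exact sequence*
$$0\to\iota_!\mathbb Z\to\widetilde{\mathcal A}\to\mathcal A\to0,\tag{5.1}$$
*where $\iota$ is the inclusion of $B\setminus B_f$ into $B$.*

*Proof:* We first show that every germ $\psi$ of $\mathcal A$ at $b$ is some $\varphi_f$. Since $\psi$ preserves $F$, it commutes with all flows. For $b\notin B_f$ the claim is therefore (T2).

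For $b\in B_f$, the map $\psi$ preserves the orientation of the circle over $b$ and fixes its focus orbits. So it preserves each arc. Take a section $s$. Lemma 3.1 gives $\psi\circ s=\varphi_f\circ s$ near $b$. Hence $\psi=\varphi_f$ on the image of $E_s$. This image contains all nearby fibers without focus orbits, so it is dense.

Two lifts of $\psi$ to the covering differ near $b$ by a deck transformation. If $b\in B_f$, only one lift fixes the $o_j$, namely $\tilde\varphi_f$. If $b\notin B_f$, all lifts are allowed, and the generating deck transformation is $\tilde\varphi_A$ for a local action $A$. This proves (5.1) and the surjectivity of $f\mapsto\tilde\varphi_f$.

Finally, suppose that $\tilde\varphi_f$ is trivial. On $B^{\rm mid}\setminus B_f$, the equation $\varphi_f=\mathrm{id}$ means that locally $f\in\mathrm{Aff}+mA$ for some integer $m$. Triviality of the lift forces $m=0$. Every point of $B$ has small neighborhoods which meet this set in a dense connected subset. Hence $f\in\mathrm{Aff}$ locally. The converse is clear. ∎

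The identification in Theorem 5.1 is compatible with all isomorphisms of realizations, since these commute with flows.

**5.2. Corollary.** *$H^p(B,\mathcal C_B^\infty/\mathrm{Aff})=0$ for $p\ge1$.*

*Proof:* The sheaf $\mathcal C^\infty_B$ is fine. The sheaf $\mathrm{Aff}$ is constant and $B$ is a contractible manifold with corners. So neither has higher cohomology. ∎

*Proof of Theorem 1.2:* By Theorem 5.1, $\mathcal A$ is abelian. For $p\ge1$, the sequence (5.1) and Corollary 5.2 give
$$H^p(B,\mathcal A)\cong H^{p+1}(B,\iota_!\mathbb Z)\cong H^p(B_f,\mathbb Z).$$
The second isomorphism comes from $0\to\iota_!\mathbb Z\to\mathbb Z_B\to\mathbb Z_{B_f}\to0$ and the contractibility of $B$. ∎

## 6. The classification

*Proof of Theorem 1.1:* Fix a base $\mathfrak B$ and a winding datum $\nu$. Realizations and their isomorphisms can be glued along open covers of $B$. By Proposition 4.3 they exist locally and are locally isomorphic. By Theorem 5.1 their automorphism sheaves are canonically identified with the abelian sheaf $\mathcal C^\infty_B/\mathrm{Aff}$. We now argue as in [Kn], §§10–11.

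Choose local realizations and, after refining, isomorphisms on the overlaps. Their failure to be compatible on triple overlaps is a class in $H^2(B,\mathcal C^\infty_B/\mathrm{Aff})$. This group vanishes by Corollary 5.2. So the isomorphisms can be corrected, and the local realizations glue to a realization $M$ over $B$.

The space $M$ is Hausdorff, because it is so locally over $B$. The map $F:M\to B$ is proper with connected fibers. Hence $M$ is connected and $\Phi$ is proper. The critical points of $F$ are those of the toric and focus models. Thus $M$ is a semitoric system with base $\mathfrak B$ and with the winding class of $\nu$. This proves surjectivity.

Now let $M$ and $M'$ have isomorphic invariants. After replacing $H$ by some $g(\Phi,H)$ and relabeling, their bases are equal. After changing the lifts $o_j$, their winding data are equal. So they are realizations of the same pair over $B$. The local isomorphisms between them form a torsor under $\mathcal C^\infty_B/\mathrm{Aff}$. Since $H^1$ vanishes, this torsor has a global section. ∎

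Call a system *simple* if each fiber of $F$ contains at most one focus orbit, that is, if the $B_j$ are disjoint. For $n=2$ this is weaker than simplicity in the sense of [PV1].

**6.1. Corollary.** *Simple semitoric systems are classified by their bases.*

## 7. Polytopes and Taylor series

In this section $B$ is compact. Put $\ell^+=\max(\ell,0)$, and let $a_\uparrow$ be the branch of $a$ with $-\frac{3\pi}2<\arg w<\frac\pi2$. It extends continuously to $\mathbb C$, with $a_\uparrow(0)=0$. Near the positive imaginary axis, $a_\uparrow+\ell^+$ is a smooth branch of $a$.

Remove from $B$ all points on or vertically above some $B_j$. What remains retracts onto the graph of $h_-$. So it carries an action $A$, unique up to $\mathrm{Aff}$.

Let $L_b$ be the set of $j$ such that $b$ lies vertically and strictly above $B_j$. Then $A$ extends continuously to $B$, and near each $b$
$$A+\sum_{j\in L_b}\ell_j^+=\sum_{j\in J_b}a_\uparrow(w_j)+\text{a smooth function}.\tag{7.1}$$
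The left side is an action if $J_b$ is empty. Indeed, these statements hold at the bottom of $B$. They propagate upward along each vertical line, because all actions have the same $c$-derivative, and passing $B_j$ replaces $a_\uparrow(w_j)$ by the smooth branch $a_\uparrow(w_j)+\ell_j^+$.

Thus $(\alpha,A)$ is a homeomorphism from $B$ onto a set
$$P=\{(\alpha,y)\mid\alpha\in\Delta,\ p_-(\alpha)\le y\le p_+(\alpha)\}.$$
It maps $B_j$ to the graph of a continuous *height function* $\eta_j$ on $W_j$. By (7.1) and Definition 4.1 we have:

(P1) Near each point $(\alpha,p_-(\alpha))$, the set $P$ is a Delzant cone. Near each point $(\alpha,p_+(\alpha))$, it becomes a Delzant cone when $\sum_{j:\,\alpha\in W_j}\ell_j^+$ is added to $y$.

(P2) Each $\ell_j$ is transversal, and $p_-<\eta_j<p_+$ on $W_j$.

By (P1), $p_-$ is convex and $p_+$ is concave, both piecewise affine. So $P$ is a convex polytope. The remaining information in the base is formal:

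**7.1. Proposition.** *Let $\mathfrak B,\mathfrak B'$ be compact bases with the same $P$ and the same $\ell_j$. Let $G$ be a diffeomorphism from a neighborhood of $B_f$ to one of $B'_f$ which preserves $\alpha$, increases along vertical lines and maps $B_j$ to $B'_j$. Assume that $q_j'\circ G-q_j$ is flat along $B_j$ for all $j$, and that $r=A'\circ G-A$ is smooth and flat along $B_f$. Then $\mathfrak B\cong\mathfrak B'$.*

*Proof:* We show that the homeomorphism $\Psi=(\alpha,A')^{-1}\circ(\alpha,A)$ is an isomorphism. The hypotheses give $\eta_j=\eta'_j$. So by (7.1), away from $B_f$ the map $\Psi$ is a diffeomorphism which preserves actions.

Near $b\in B_f$ we have
$$\frac{\partial A}{\partial c}=-\frac1{2\pi}\sum_{j\in J_b}\frac{\partial q_j}{\partial c}\log|w_j|+\text{a smooth function}.$$
This is at least $1$ near $b$, and its derivatives are bounded by negative powers of $\min|w_j|$. Hence, for $0\le t\le1$, the function
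$$v_t=-\,r\Big/\frac{\partial(A+tr)}{\partial c}$$
is smooth near $B_f$ and flat along it. The flow $G_t$ of $v_t\,\partial_c$ satisfies $(A+tr)\circ G_t=A$, and it agrees with the identity to infinite order along $B_f$. So $\Psi=G\circ G_1$ near $B_f$. This map is a diffeomorphism and respects the classes of the $q_j$. ∎

Assume now that the $B_j$ are disjoint. Write $k\prec j$ if $W_j\cap W_k\ne\emptyset$ and $\eta_k<\eta_j$ there. The intersection is convex, so it suffices to test this at one point. By (7.1),
$$S_j=A+\sum_{k\prec j}\ell_k^+-a_\uparrow(w_j)$$
is smooth near $B_j$. Express it in the coordinates $(\alpha,q_j)$, and let $\sigma_j$ be its infinite jet along $W_j\times\{0\}$. This is a power series in $\ell_j$ and $q_j$ whose coefficients are smooth functions on $W_j$. By (3.2) it does not depend on the representative $q_j$. Its constant term satisfies

(P3) $\ \sigma_j|_{W_j\times\{0\}}=\eta_j+\sum_{k\prec j}\ell_k^+$.

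**7.2. Theorem.** *Isomorphism classes of compact simple semitoric systems correspond bijectively to the following data:*

*i) an $n$-dimensional convex polytope $P\subset\mathfrak t^*\times\mathbb R$,*

*ii) finitely many $\ell_j\in\mathrm{Aff}$, with continuous functions $\eta_j$ on their walls whose graphs are disjoint,*

*iii) jets $\sigma_j$ of smooth functions along $W_j\times\{0\}\subset\Delta\times\mathbb R$,*

*subject to (P1), (P2) and (P3). The data are taken up to relabeling, and up to adding one element of $\mathrm{Aff}$ to $p_\pm$, to all $\eta_j$ and to all $\sigma_j$.*

*Proof:* By Corollary 6.1 we have to classify bases. If two bases have the same data, define $G$ near $B_j$ by $q_j'\circ G=q_j$. Proposition 7.1 shows that they are isomorphic.

Conversely let data be given, and choose smooth functions $S_j$ with jets $\sigma_j$. We define charts on $P$. Near a point $(\alpha_0,y_0)$ which is on no graph, use $(\alpha,y+\sum\ell_k^+)$, where the sum is over those $k$ with $\alpha_0\in W_k$ and $\eta_k(\alpha_0)<y_0$. Declare the second coordinate to be an action. Near the graph of $\eta_j$, use the inverse of
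$$(\alpha,q)\mapsto\Big(\alpha,\ a_\uparrow(\ell_j+iq)+S_j(\alpha,q)-\sum_{k\prec j}\ell_k^+\Big).$$
The $q$-derivative of the second component tends to $+\infty$ at $W_j\times\{0\}$. So by (P3), this map is a homeomorphism from a neighborhood of $W_j\times\{0\}$ onto a neighborhood of the graph.

Off the graphs, two charts of the first kind differ by an element of $\mathrm{Aff}$. A chart of the first kind is expressed in one of the second kind by a branch of $a(w_j)+S_j$ modulo $\mathrm{Aff}$. Hence the charts are smoothly compatible.

It remains to find a smooth function $c$ on $P$ with positive vertical derivative. Over a small open subset of $\Delta$, the set $P$ is covered by a vertical chain of charts. Two consecutive vertical coordinates $c_1,c_2$ are joined by $(1-\chi)c_1+\chi\cdot(c_2+C)$, with $\chi$ an increasing cutoff and $C$ large. The resulting functions are patched by a partition of unity on $\Delta$. Now $(\alpha,c)$ embeds $P$ into $\mathfrak t^*\times\mathbb R$. By (P1) and (P2), the image is a semitoric base with the given data. ∎

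**Remark:** For $n=2$ the walls are points, and Theorem 7.2 recovers the compact case of [PV1], [PV2]. As in [PPT], the twisting index is contained in the coefficient of $\ell_j$ in $\sigma_j$.

Finally, we show that the winding class cannot be dropped from Theorem 1.1.

**7.3. Corollary.** *For every $n\ge3$ there are infinitely many pairwise non-isomorphic compact semitoric systems which have the same base and are locally isomorphic over it.*

*Proof:* Write $\alpha=(x,u)\in\mathbb R\times\mathbb R^{n-2}$, with the standard lattice. Put
$$w_1=x+ic,\qquad w_2=x+i\big(c-\varepsilon(3u_1-1)(3u_1-2)\big),\qquad A=a_\uparrow(w_1)+a_\uparrow(w_2).$$
The function $A$ is strictly increasing in $c$ as long as $|w_1|,|w_2|<1$. Let $\mu=2a_\uparrow(i/4)$ and
$$B=\{|x|\le\delta,\ u\in[0,1]^{n-2},\ |c|\le\tfrac12,\ A\ge-\mu,\ A+2x^+\le\mu\}.$$
For small $\delta,\varepsilon>0$ the functions $h_\pm$ are close to $\pm\frac14$. Near the bottom $A$ is smooth, and near the top $A+2x^+$ is smooth. In these coordinates $B$ is locally a box. So $B$ is a semitoric base, with $B_j=\{w_j=0\}$ and with the branches of $a(w_1)+a(w_2)+\mathrm{Aff}$ as actions.

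The set $B_1\cap B_2$ has two components, given by $u_1=\frac13$ and $u_1=\frac23$. The two values of $\nu_{12}$ are arbitrary integers, and the winding class is their difference. An automorphism of the base preserves $\alpha$ and the vertical order. So it preserves $B_1$, $B_2$ and both components of their intersection.

By Theorem 1.1 we obtain one system for each integer, and no two are isomorphic. They are locally isomorphic by Theorem 3.2 and (T2), since a set with at most two elements has only one cyclic order. ∎

## References

[CB] Castaño-Bernard, R.: Symplectic invariants of some families of Lagrangian $T^3$-fibrations. *J. Symplectic Geom.* **2** (2004)

[Del] Delzant, T.: Hamiltoniens périodiques et images convexes de l'application moment. *Bull. Soc. Math. France* **116** (1988)

[Du] Duistermaat, J.: On global action-angle coordinates. *Comm. Pure Appl. Math.* **33** (1980)

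[El] Eliasson, L. H.: Hamiltonian systems with Poisson commuting integrals. Thesis, Stockholm (1984)

[HS] Haefliger, A.; Salem, E.: Actions of tori on orbifolds. *Ann. Global Anal. Geom.* **9** (1991)

[KT] Karshon, Y.; Tolman, S.: Classification of Hamiltonian torus actions with two-dimensional quotients. *Geom. Topol.* **18** (2014)

[Kn] Knop, F.: Automorphisms of multiplicity free Hamiltonian manifolds. *J. Amer. Math. Soc.* **24** (2011)

[LMTW] Lerman, E.; Meinrenken, E.; Tolman, S.; Woodward, C.: Nonabelian convexity by symplectic cuts. *Topology* **37** (1998)

[LT] Lerman, E.; Tolman, S.: Hamiltonian torus actions on symplectic orbifolds and toric varieties. *Trans. Amer. Math. Soc.* **349** (1997)

[MZ] Miranda, E.; Zung, N. T.: Equivariant normal form for nondegenerate singular orbits of integrable Hamiltonian systems. *Ann. Sci. École Norm. Sup.* **37** (2004)

[PPT] Palmer, J.; Pelayo, Á.; Tang, X.: Semitoric systems of non-simple type. *Rev. R. Acad. Cienc. Exactas Fís. Nat. Ser. A Mat.* **118** (2024)

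[PT] Pelayo, Á.; Tang, X.: Vũ Ngọc's conjecture on focus-focus singular fibers with multiple pinched points. *J. Fixed Point Theory Appl.* **26** (2024)

[PV1] Pelayo, Á.; Vũ Ngọc, S.: Semitoric integrable systems on symplectic 4-manifolds. *Invent. Math.* **177** (2009)

[PV2] Pelayo, Á.; Vũ Ngọc, S.: Constructing integrable systems of semitoric type. *Acta Math.* **206** (2011)

[PV3] Pelayo, Á.; Vũ Ngọc, S.: First steps in symplectic and spectral theory of integrable systems. *Discrete Contin. Dyn. Syst.* **32** (2012)

[RWZ] Ratiu, T.; Wacheux, C.; Zung, N. T.: Convexity of singular affine structures and toric-focus integrable Hamiltonian systems. *Mem. Amer. Math. Soc.* **287** (2023)

[Sch] Schwarz, G.: Smooth functions invariant under the action of a compact Lie group. *Topology* **14** (1975)

[Sj] Sjamaar, R.: Convexity properties of the moment mapping re-examined. *Adv. Math.* **138** (1998)

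[ST] Sepe, D.; Tolman, S.: Connectedness of fibers beyond semitoric systems I: the non-degenerate case. Preprint (2024)

[VN1] Vũ Ngọc, S.: On semi-global invariants for focus-focus singularities. *Topology* **42** (2003)

[VN2] Vũ Ngọc, S.: Moment polytopes for symplectic manifolds with monodromy. *Adv. Math.* **208** (2007)

[VW] Vũ Ngọc, S.; Wacheux, C.: Smooth normal forms for integrable Hamiltonian systems near a focus-focus singularity. *Acta Math. Vietnam.* **38** (2013)

[Wa] Wacheux, C.: Systèmes intégrables semi-toriques et polytopes moment. Thesis, Rennes (2013)

[Zu] Zung, N. T.: Symplectic topology of integrable Hamiltonian systems II: topological classification. *Compositio Math.* **138** (2003)
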